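\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bQ}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\GSp}{{\rm GSp}}
\newcommand{\Fl}{{\rm Fl}}

\title[Semisimplicity and open image for the Dwork family]
{Semisimplicity and open image for the Dwork family over all number fields}
\author{Claude}
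\date{Autonomous unpublished manuscript}
\keywords{The Dwork family, Galois representations, semisimplicity, the Tate conjecture}

\begin{document}
\maketitle

\begin{abstract}
Let $N\ge5$ be odd. We prove that for all but finitely many algebraic numbers $t$, with no bound on the degree of $t$, the Galois representations of rank $N-1$ attached to the Dwork hypersurface with parameter $t$ are semisimple for every prime $\ell$, and the $2$-adic one has open image in $\GSp_{N-1}$. The $2$-adic Tate conjecture for all tensor powers follows. We also prove a semisimplicity theorem for more general pencils with Hodge numbers one.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the Galois representations carried by the individual fibres of the Dwork family. We first describe the background.

In the work of Harris, Shepherd-Barron and Taylor \cite{HSBT} and its sequel \cite{BGHT}, one chooses fibres with maximally unipotent reduction at some place, and this controls their Galois representations. Yamauchi \cite{Y} took up the prime $2$. He studied the mod $2$ monodromy and, building on \cite{TY}, proved the automorphy of many quintic fibres. His theorems assume that a certain trinomial is irreducible. They describe the $\ell$-adic representations for odd $\ell$ only up to semisimplification, and over totally real fields they leave open the possibility of a symmetric cube. Two basic questions lie behind these restrictions. Is the representation of a fibre semisimple, as Grothendieck and Serre conjectured? Is its image as large as the monodromy allows?

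Cadoret and Tamagawa \cite{CT} proved that, for fixed $\ell$ and $d$, the image is open for all but finitely many parameters of degree at most $d$. The bound on the degree cannot be dropped in general, as elliptic curves with complex multiplication show. For the Dwork family in dimension at least three, the Zilber--Pink and Mumford--Tate conjectures predict that it can be dropped. The results of Baldi, Klingler and Ullmo \cite{BKU}, and their $\ell$-adic version by Kreutz \cite{Kr}, concern loci of positive dimension and do not see isolated points. See \cite{BBU} for the existence of generic algebraic points, and \cite{OAI} for curves in the moduli space of abelian surfaces.

Let $N\ge5$ be odd and put $n=N-1$. For a number field $K$ and $t\in K$ with $t^N\ne1$, consider
$$Y_t:\ X_1^N+\cdots+X_N^N=NtX_1\cdots X_N .$$
The group $H_0=\{(\zeta_i)\in\mu_N^N\mid\prod\zeta_i=1\}/\mu_N$ acts on $Y_t$. The space $V_{t,\ell}=H^{N-2}_{\text{\'et}}(Y_{t,\bQ},\Q_\ell)^{H_0}$ gives a representation $\rho_{t,\ell}:G_K\to\GSp_n(\Q_\ell)$.

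\begin{thm}\label{main1}
There is a finite set $\Sigma_N\subset\bQ$ such that the following hold for every number field $K$ and every $t\in K\setminus\Sigma_N$ with $t^N\neq1$.
\begin{enumerate}
\item The representation $\rho_{t,\ell}$ is semisimple for every prime $\ell$.
\item The image of $\rho_{t,2}$ is open in $\GSp_n(\Q_2)$.
\item For all $m$ and $j$, every class in $V_{t,2}^{\otimes m}(j)$ fixed by an open subgroup of $G_K$ is a $\Q_2$-linear combination of classes of algebraic cycles on $Y_t^m$.
\end{enumerate}
\end{thm}

In particular, the symmetric cube alternative of \cite[Section 6]{Y} occurs for only finitely many $t$ in all totally real fields together.

The proof of (2) uses the shape of Frobenius in characteristic two. Semisimplicity by itself needs no information about the supersingular fibres, and holds much more generally. Let $T\subset\mathbb A^1_\Q$ be open, let $n\ge4$ be even, and let $V$ be a summand of the $(n-1)$st cohomology of a smooth projective family over $T$, cut out by a self-adjoint algebraic projector. Assume:
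\begin{enumerate}
\item[(H1)] The Hodge numbers $h^{i,n-1-i}$ of $V$ all equal $1$, and the monodromy group is Zariski dense in $\Sp_n$.
\item[(H2)] Two non-constant maps from a complex curve to $T$ are equal if the two pull-backs of the local system $V$ are isomorphic.
\end{enumerate}

\begin{thm}\label{main2}
Let $p$ be a sufficiently large prime at which $V$ is generically ordinary. Then $V_{t,p}$ is semisimple for all but finitely many $t\in T(\bQ)$ that are integral points of $T$ at all places above $p$.
\end{thm}

\begin{rmk}
The set $\Sigma_N$ contains the Fermat point $0$, and we do not determine it. Non-trivial exceptional points exist in similar families \cite{CS}. We prove openness only for $\ell=2$, and we do not treat even $N$.
\end{rmk}

The method is local at one prime $p$. A small Galois image puts the Hodge flags at all the $p$-adic conjugates of $t$ in special position. Four conjugates lying in a fixed affinoid tube are too many for the Ax--Schanuel theorem. We show that such conjugates exist unless $t$ has local degree at most three, and we treat the remaining points by linear algebra. The use of $p$-adic period maps together with Ax--Schanuel comes from Lawrence and Venkatesh \cite{LV}. The idea of comparing a point with its inertia and Frobenius conjugates goes back to work on the Manin--Mumford conjecture, in particular \cite{Co} and \cite{Bu}.

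The paper is arranged as follows. Section \ref{DFI} recalls the Dwork family and shows that it is ordinary in characteristic two away from the Fermat point. Section \ref{GRI} translates a small Galois image into conditions on flags. Section \ref{DFII} contains the transcendence input, Section \ref{GRII} bounds the local degree, and Section \ref{small} treats points of small degree. The theorems are proved in Section \ref{proofs}.

\subsection{Notation}
We write $n=2g$, $G=\Sp_n$ and $\fg={\rm Lie}\,G$. The flag variety $\Fl$ of $G$ has dimension $g^2$. Unless stated otherwise, Hodge weights and slopes are shifted so that the weights are $\pm\frac12,\dots,\pm(g-\frac12)$. A \emph{grading element} is an element of $\fg$ with these eigenvalues; it splits a unique flag. We fix $\bQ\subset\C_p$, with valuation $v(p)=1$. We write $K_0$ for the maximal unramified extension of $\Q_p$ and $\sigma$ for its Frobenius.

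\section{The Dwork family I: even characteristic}\label{DFI}

\subsection{The family}
Let $T=\mathbb A^1\setminus\mu_N$, and let $\M$ be the $H_0$-invariant part of the middle de Rham cohomology. Put $z=t^N$, $\la=1/z$ and $\theta=\la\,d/d\la$. The following facts are standard \cite[\S1]{HSBT}, \cite{BH}.

Condition (H1) holds. Over $t\ne0$ the top Hodge line has a generator $\omega$ with
\begin{equation}\label{PF}
\theta^n\omega=\la\prod_{j=1}^n\Big(\theta+\frac jN\Big)\omega .
\end{equation}
The local monodromy is regular unipotent at $z=\infty$ and a transvection at $z=1$. The exponents at $z=0$ are the $j/N$. The action $t\mapsto\zeta t$ of $\mu_N$ lifts to the family. The fibre of $\M$ at $0$ is a sum of lines $D_1,\dots,D_n$, where $D_j$ has Hodge weight $N/2-j$ and $\mu_N$ acts on it by the $j$th power of a fixed faithful character.

\subsection{Residue discs}
We treat two cases together. \emph{Case D} is the Dwork family with $p=2$. \emph{Case G} is the situation of Theorem \ref{main2}; there we put $N=1$ and again write $\M$ for the de Rham realization.

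In both cases $\M$ is an overconvergent $F$-isocrystal \cite{Be}. Let $A(t)$ be its Frobenius for the lift $t\mapsto t^p$. Each irreducible representation $E$ of $G$ gives an overconvergent $F$-isocrystal $\M_E$, and \emph{$\M_E$ is irreducible}. Indeed, after a tame cover the local monodromy is unipotent. A subobject then extends logarithmically \cite{Ke}, hence is algebraic, and (H1) applies.

Each residue disc of $\mathbb P^1$ has a centre $a$, which is $0$, $\infty$ or a Teichm\"uller point, and a coordinate $u=t-a$ or $u=1/t$. We call the disc \emph{good} if it reduces to a point of $T$. In Case G only good discs will occur.

For a good disc let $D=D_a$ be the $K_0$-space of horizontal sections, and put $\cN=0$. It carries the Frobenius
\begin{equation}\label{frob}
(\varphi\bv)(t)=A(t)\bv^\sigma(t^p).
\end{equation}
We write $\varphi=\Phi\circ\sigma$, with $\Phi:D_{a^p}\to D_a$ linear. On the other discs of Case D we have $\M=(D\otimes\mathcal O,\,d+\cN\,du/u)$ for a $(\varphi,\cN)$-module $D$, and (\ref{frob}) holds near the boundary for $\bv\in\ker\cN$. In either case the Hodge filtration is an analytic map $F$ from the disc to the flag variety of $D$.

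\begin{prop}\label{comp}
Let $x\in T(\bQ_p)$ lie in one of these discs. Then $D_{\rm pst}(V_{x,p})$ is isomorphic to $D$, compatibly with $\varphi$ and the pairing. Its monodromy operator is a non-zero multiple of $\cN$, and its Hodge flag is $\exp(c\cN)F(x)$ for some $c$. In a good disc the isomorphism is canonical.
\end{prop}

\begin{proof}
For good discs this is the crystalline comparison theorem together with \cite{BO83}.

At $t=\infty$ the Dwork family has a semistable blow-up over $\Z_2[[u]]$, by \cite[Lemma 2.1]{Qi}. At $t\in\mu_N$ the fibre has only ordinary double points, also in characteristic two, since the determinant of the Hessian is a power of $N$ up to sign. So the family becomes semistable after putting $u=w^2$ and blowing up these points.

In both cases $Y_x$ has, over a finite extension, a log smooth model of Cartier type pulled back from the semistable family. By base change its Hyodo--Kato cohomology is the fibre at the centre. The Hyodo--Kato isomorphism is the Frobenius-equivariant trivialization over the disc, up to a factor $\exp(c\cN)$ \cite[\S5]{HK}. Now apply the semistable comparison theorem \cite{Ts}, \cite{Bei} and take $H_0$-invariants.
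\end{proof}

\subsection{Ordinarity}

\begin{prop}\label{ord}
In Case D, for every centre $a\ne0$ the unshifted slopes of $D_a$ are $0,1,\dots,n-1$.
\end{prop}

\begin{proof}
Over $R=\Z_2[t,(t^N-1)^{-1}]$, the module $\M$ and its Hodge graded pieces are locally free and commute with base change \cite{De73}. Up to units, the Kodaira--Spencer maps are multiplication by $X_1\cdots X_N$ on the invariant part of the Jacobian ring. This part is spanned by the powers of that monomial and contains the socle. So the maps are isomorphisms, and $\omega,\theta\omega,\dots,\theta^{n-1}\omega$ is a basis over $R[1/t]$.

Write $P(\theta)=\prod_{i=1}^g(\theta+2i/N)=\sum_ke_k\theta^{g-k}$. Then $e_0=1$ and the other $e_k$ are even. With $\eta=\la P(\theta)\omega$, equation (\ref{PF}) reads $\theta^n\omega=\sum_k(-1)^ke_k\theta^{g-k}\eta$. Put
$$b_i=\theta^{i-1}\omega\quad(1\le i\le g),\qquad b_{g+k+1}=\theta b_{g+k}-(-1)^ke_k\eta\quad(0\le k\le g).$$
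Then $b_{n+1}=0$ and $\eta=\frac{\la}{1-\la}\sum_ke_kb_{g+1-k}$. So $b_1,\dots,b_n$ is a basis adapted to the Hodge filtration, in which the connection has logarithmic poles with nilpotent residues at $\la=0$ and $\la=1$.

Modulo $2$ we have $\theta b_i=\kappa_ib_{i+1}$, where $\kappa_g=(1+\la)^{-1}$ and the other $\kappa_i$ are $1$. Hence the $p$-curvature $\psi=\theta^2-\theta$ satisfies
$$\psi b_i\equiv\kappa_i^2b_{i+1}\pmod{b_{i+2},\dots,b_n}.$$
So $\psi$ is regular nilpotent. The conjugate filtration is $\psi$-stable, and must therefore consist of the spans $\langle b_i,\dots,b_n\rangle$.

The inverse Cartier isomorphisms send $b_i$ to $c_ib_i$ on the graded pieces, for units $c_i$. They carry the Frobenius pull-back of the Kodaira--Spencer map to the graded $p$-curvature \cite[Theorem 3.2]{Ka72}. Thus all the $c_i$ are equal. By (\ref{PF}), $(1-\la)\langle\omega,\theta^{n-1}\omega\rangle$ is constant, hence so is $\langle b_1,b_n\rangle$. Compatibility with the pairing gives $c_1c_n=1$, so $c_i=1$.

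By Mazur's theorem \cite[Theorem 8.26]{BO78}, divided Frobenius induces the inverse Cartier isomorphisms. So for any Frobenius lift and any $m$, the matrix of Frobenius on $\wedge^m\M$ is divisible by $2^{m(m-1)/2}$, and the quotient is congruent modulo $2$ to the projector onto $b_{n-m+1}\wedge\dots\wedge b_n$. This gives the slopes in the good discs.

In the other discs use the lift $u\mapsto u^2$. The Frobenius matrix is a horizontal map between logarithmic connections with nilpotent residues, so it is holomorphic on the disc. By the maximum principle the same congruences hold at the centre.
\end{proof}

\subsection{Correspondences}
The following lemma replaces (H2) in Case D.

\begin{lem}\label{corr}
Let $t_1,t_2$ be non-constant functions on a smooth projective complex curve. If the two pull-backs of the Dwork local system are isomorphic on an open subset, then $t_1^N=t_2^N$.
\end{lem}

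\begin{proof}
Put $z_i=t_i^N$. The pull-backs are irreducible, so the isomorphism respects the Hodge filtrations \cite[1.13]{De87}. For a point $Q$ of the curve, let $m_i$ be the ramification index of $z_i$ at $Q$. The local monodromy shows that $z_1$ and $z_2$ take the value $1$ at the same points, and likewise the value $\infty$.

If $z_i(Q)=1$, the single-valued periods of the top Hodge line vanish at $Q$ to the orders $0,m_i,\dots,(n-2)m_i$, up to a common shift. So $m_1=m_2$.

Near $\la=0$ the Hodge flag lies in the big cell defined by the monodromy filtration. Let $\ell_1,\dots,\ell_g$ be its simple root coordinates. The function $y=d\ell_g/d\ell_1$ is intrinsic up to a constant factor, and holomorphic in $\la$. It is non-constant, because the period map is Zariski dense. If $z_i(Q)=\infty$, comparing the orders of $y-y(0)$ at $Q$ gives $m_1=m_2$.

Hence $1-z_1=c(1-z_2)$ for a constant $c$. Suppose $c\ne1$ and take $Q$ with $z_1(Q)=0$. Then $m_1=m_2$ and $z_2(Q)\ne0,1,\infty$. Consecutive orders of periods at $Q$ differ by $m_1/N$ for $z_1$ and by $m_1$ for $z_2$, a contradiction.
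\end{proof}

\section{Galois representations I: exceptional fibres}\label{GRI}

In Case D, we call $x\in T(\bQ)$ \emph{exceptional} if the image of $\rho_{x,2}$ is not Zariski dense in $\GSp_n$. In Case G, we call $x$ exceptional if it is integral above $p$ and $V_{x,p}$ is not semisimple. These notions are stable under conjugation over $\Q$.

A \emph{type} is a homogeneous $G$-variety $\cP$ together with subvarieties $Z_\xi\subset\Fl$ for $\xi\in\cP$, of one of the following two kinds.
\begin{itemize}
\item \emph{Isotropic.} Take a non-empty set $J$ of weights with $J\cap-J=\emptyset$ and $\deg J:=\sum_{j\in J}j\ge0$. Then $\cP$ is the variety of isotropic subspaces $W$ of dimension $|J|$, and $Z_W$ consists of the flags that induce the weights $J$ on $W$.
\item \emph{Reductive.} Take a proper subalgebra of $\fg$ containing a grading element, which either acts irreducibly or is a product of $\mathfrak{sp}$'s and $\mathfrak{gl}$'s of rank $g$. Then $\cP$ is its conjugacy class, and $Z_\fh$ consists of the flags split by a grading element of $\fh$.
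\end{itemize}
There are finitely many types.

\begin{lem}\label{xi}
Every exceptional point has a conjugate $x$ over $\Q$ with the following property. For some type there is a point $\xi(x)\in\cP(D)$, defined over $K_0$ and stable under $\varphi$ and $\cN$, with $F(x)\in Z_{\xi(x)}$. In Case G the type is isotropic. In good discs we have $\xi(\tau x)=\tau\xi(x)$ for $\tau\in G_{\Q_p}$, and $\xi(\zeta x)=\zeta\xi(x)$ for $\zeta\in\mu_N$.
\end{lem}

\begin{proof}
Put $V=V_{x,p}$ and $K=\Q(x)$, and let $\mathcal G$ be the Zariski closure of the Galois image.

Suppose that the Lie algebra $\mathfrak u$ of the unipotent radical of $\mathcal G$ is non-zero. Let $W$ be the last non-zero term of $V\supset\mathfrak uV\supset\mathfrak u^2V\supset\cdots$. It is killed by $\mathfrak u$ and contained in $\mathfrak uV$, so it is isotropic. It is also $G_K$-stable. The character $\det W$ is Hodge--Tate, so it comes from an algebraic Hecke character, and it is pure of weight $(n-1)\dim W$. Hence the sums $\deg J$ of the Hodge weights of $W$, taken over all embeddings $K\to\bQ_p$, add up to zero. Choose an embedding with $\deg J\ge0$.

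Now suppose that $\mathcal G$ is reductive. We are in Case D, and $\fh'=({\rm Lie}\,\mathcal G+\text{scalars})\cap\fg$ is proper. The Hodge filtration is a filtration on a fibre functor of ${\rm Rep}\,\mathcal G$. So it is split by a grading element of the de Rham form of $\fh'$. In particular $V\otimes\bQ_p$ is multiplicity free under $\fh'$. If it is irreducible, put $\fh=\fh'$. Otherwise let $\fh$ be the stabilizer in $\fg$ of all the irreducible summands.

Apply Proposition \ref{comp} to $W$ or $\fh$. Note that $Z_\xi$ is stable under $\exp(c\cN)$. The last assertion holds because $W$ and $\fh$ depend only on ${\rm Lie}\,\mathcal G$.
\end{proof}

From now on an exceptional point comes with such a $\xi(x)$. Since $\xi(x)$ is $\cN$-stable, we can view it as a horizontal subbundle on the residue disc, punctured if the disc is not good.

Fix a type. Let $c$ be the codimension of $Z_\xi$, and put $d=\dim\cP$. Let $S_k\subset\Fl^k$ be the closure of $\bigcup_\xi Z_\xi^k$. It is $G$-stable, of codimension at least $kc-d$.

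\begin{lem}\label{count}
\begin{enumerate}
\item We have ${\rm codim}\,S_4\ge4$ and ${\rm codim}\,S_3\ge2$. If $n\ge6$ or the type is isotropic, then ${\rm codim}\,S_3\ge3$.
\item For a grading element $\nu$, the points $\xi$ stable under $\nu$ form a set of dimension less than $c$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) we show that $c\ge2$, and that $3c-d$ satisfies the bounds stated for $S_3$.

\emph{Isotropic type.} Put $a=|J|$, and let $M$ be the set of weights outside $\pm J$. Let $\alpha$ count the pairs $(j,m)\in J\times M$ with $m<j$. Let $\beta$ and $\beta'$ count the two-element subsets of $J$ with positive and with negative sum. Let $\pi$ count the positive elements of $J$.

The graded tangent space of $\cP$ at $W$ is ${\rm Hom}(W,W^\perp/W)\oplus{\rm Sym}^2W^*$, and $c$ is the number of its negative weights. So
$$c=\alpha+\beta+\pi,\qquad d=a(n-a)-\beta-\beta'.$$
Counting the weights below each $j\in J$ gives $\alpha+2\beta+\pi=\deg J+a(n-a)/2$. Therefore
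$$3c-d=\alpha+\pi+\beta'+2\deg J .$$
We always have $\pi\ge1$. If $a=1$, then $\alpha\ge1$ and $2\deg J\ge1$. If $a=2$, then $\deg J\ge1$. If $a=3$, then $2\deg J\ge1$ and $\pi+\beta'\ge2$. If $a\ge4$, then $\pi+\beta'\ge3$. So $3c-d\ge3$ in all cases. If $a\ge2$ and $\pi=1$, then $\beta\ge1$; hence $c\ge2$ in all cases. In (2) the set is finite.

\emph{Reductive type.} Let $r$ be the rank of $\fh$, and grade $\fh\subset\fg$ by a grading element of $\fh$. The grading elements of $\fh$ form finitely many conjugacy classes, so $Z_\fh$ is a finite union of copies of the flag variety of $\fh$. Hence
$$c=\sum_{k>0}\dim\fg_k/\fh_k,\qquad d\le\dim\fg/\fh=2c+g-r .$$
If $\fh$ is reducible, then $r=g$ and $3c-d\ge c\ge\min(2g-2,\,g(g+1)/2)$, which suffices.

Suppose $\fh$ is irreducible. Its roots of degree one are simple, so $\dim\fg_1/\fh_1\ge g-r$. Hence
$$3c-d\ge c-(g-r)\ge\sum_{k\ge2}\dim\fg_k/\fh_k .$$
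An irreducible subalgebra of $\fg$ containing a nilpotent element of rank one is $\fg$ itself \cite[Chapter 1]{Ka90}. Each $\fg_k$ with $k=3,5,\dots,n-1$ contains such an element, so the sum is at least $g-1$. This suffices for $g\ge4$. For $g=3$ the algebra is $\mathfrak{sl}_2$ or $\mathfrak{sl}_2\times\mathfrak{so}_3$, and the sum is at least $5$. For $g=2$ it is $\mathfrak{sl}_2$, and the sum is $2$.

For (2), the algebra $\fh$ is its own normalizer, so it is $\nu$-stable only if it contains $\nu$. The pairs $(\fh,\nu)$ with $\nu\in\fh$ form finitely many $G$-orbits, of dimension $\dim G-r$. The orbit of $\nu$ has dimension $\dim G-g$. So the set has dimension at most $g-r<c$.
\end{proof}

\begin{lem}\label{opp}
Let the type be isotropic. Two opposite flags never lie in the same $Z_W$. If a pair of flags lies in a $G$-orbit of codimension one in $\Fl^2$, then the $W$ with both flags in $Z_W$ form a set of dimension at most $\min(|J|,2)-2\deg J$.
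\end{lem}

\begin{proof}
Choose a basis splitting both flags $F,F'$, and let $F^-$ be the flag opposite to $F$ in this basis. In the ordinary Grassmannian, the subspaces with weights $J$ for $F$ and $J'$ for $F^-$ form an open Richardson variety. It is empty or has dimension $-\deg J-\deg J'$, and in dimension zero we have $J'=-J$.

If $F'=F^-$, then $J'=J$, which forces $J=-J$. In the second case $F'$ and $F^-$ differ by a simple reflection, so $\deg J'\ge\deg J-\min(|J|,2)$.
\end{proof}

\section{The Dwork family II: functional transcendence}\label{DFII}

We use the following Ax--Schanuel theorem \cite[Theorem A]{BCFN}. Consider a flat algebraic principal bundle whose group $G'$ is semisimple and equal to the differential Galois group. If a horizontal analytic arc has Zariski closure of dimension at most $\dim G'$, then its projection lies in a subvariety of the base over which the Galois group is smaller. By Seidenberg's embedding theorem \cite{Se}, this also applies to formal arcs over $\C_p$.

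\begin{prop}\label{AS}
Let $x_1,\dots,x_k$ be non-constant formal arcs in $T$ over $\C_p$, with the $x_i^N$ pairwise distinct. Trivialize each $x_i^*\M$ by a horizontal symplectic basis. Then the Zariski closure in $\Fl^k$ of the tuple of Hodge flags has codimension at most $k-1$.
\end{prop}

\begin{proof}
Apply the theorem to the $G^k$-bundle of symplectic frames over $T^k$. Consider an irreducible subvariety of $T^k$ containing the arc. Its monodromy is dense in each factor $G$. By Lemma \ref{corr} or (H2), and Goursat's lemma, it is dense in each product of two factors. Hence it is dense in $G^k$.

So the $x_i$ and the fundamental matrices generate a field of transcendence degree at least $k\dim G+1$. Passing from these data to the flags loses at most $k+k(\dim G-g^2)$.
\end{proof}

\begin{cor}\label{tube}
Let $\mathcal T\subset T^k$ be an affinoid subdomain, with horizontal symplectic similitudes ${\rm pr}_i^*\M\to{\rm pr}_1^*\M$ over it. Let $S\subset\Fl^k$ be closed of codimension at least $k$. Assume that $S$ is $G$-stable, or that $\mathcal T$ is a product of discs on which we fix a horizontal basis.

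Let $\mathcal X\subset\mathcal T$ be a set on which each coordinate has finite fibres. Suppose that at each point of $\mathcal X$ the $x_i^N$ are pairwise distinct and the transported Hodge flags lie in $S$. Then $\mathcal X$ is finite.
\end{cor}

\begin{proof}
The points whose flags lie in $S$ form a closed analytic subset of $\mathcal T$. It has finitely many irreducible components. If one of them contains infinitely many points of $\mathcal X$, then on it each $x_i$ is non-constant and no $x_i^N-x_j^N$ vanishes identically. A general formal arc in this component contradicts Proposition \ref{AS}.
\end{proof}

\section{Galois representations II: the local degree}\label{GRII}

\subsection{Ramification}
For $x\in T(\bQ_p)$ put $s(x)=v(u(x))$, where $u$ is the coordinate on the residue disc of $x$. As $s(x)\to0$, the value $|h(x)|$ of a fixed rational function $h$ tends to its Gauss norm, uniformly over all residue discs. Likewise $A(x)$ stays bounded.

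\begin{lem}\label{cluster}
For each type there is $\ve>0$ with the following property. If $x$ is exceptional of this type and $s(x)$ is small enough, then the disc $v(t-x)\ge\ve$ contains at least four conjugates of $x$ over $K_0$.
\end{lem}

\begin{proof}
The line $\det\xi(x)$ lies in an exterior power of $D$ or of $\fg$, and is not $G$-stable. So it has a non-zero projection to a non-trivial irreducible summand $E$, for which there are finitely many choices. A generator $\bv$ of this projection is a horizontal section of $\M_E$, defined over $K_0$. It is an eigenvector of $\varphi$ whose slope is bounded in terms of $E$.

The Hodge weight of $\bv$ at $x$ is at least $0$. The lowest Hodge weight of $\M_E$ is negative and has multiplicity one. Let $L_0$ be a rational linear form on $\M_E$ that defines the corresponding quotient line, and put $f=L_0(\bv)$. Then $f(x)=0$, and so $f$ vanishes at every conjugate of $x$ over $K_0$.

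The connection gives rational linear forms $L_j$ with $f^{(j)}/j!=L_j(\bv)$. Let $m+1$ be the rank of $\M_E$. Since $\M_E$ is irreducible, $L_0,\dots,L_m$ are independent. We measure vectors in a fixed rational basis, and write $|\cdot|_s$ for the supremum norm on the circle $v(u)=s$. The constants below do not depend on $x$.

\emph{Step 1. For small $s$, the function $f$ has at most $C/s$ zeros on the circle $v(u)=s$.}

Independence of the $L_j$ and Cauchy's estimates give $|\bv|_s\le C_1|f|_s$. The map $t\mapsto t^p$ sends the circle $s/p$ of our disc onto the circle $s$ of the conjugate disc. As $\bv$ is an eigenvector, (\ref{frob}) gives $|\bv|_{s/p}\le C_2|\bv|_s$. Hence $|f|_{s/p}\le C_3|f|_s$.

The number of poles of $f$ in the disc is at most some constant $b$. If $f$ has $Z$ zeros on the circle $s$, Jensen's formula gives $(Z-b)(s-s/p)\le\log_pC_3$. This proves the claim.

\emph{Step 2. For each $k$ there is $\ve>0$ such that, for small $s(x)$, the function $f$ has at least $k$ zeros in $v(t-x)\ge\ve$.}

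Let $\mathcal E$ be the completion of $\Q_p(t)$ for the Gauss norm. Tsuzuki \cite[\S1.3]{Tsu} proved that an irreducible overconvergent $F$-isocrystal on a curve is pure of bounded quotient, in the sense of \cite{ChT}. Applied to the dual of $\M_E$, this says that the horizontal sections of $\M_E$ that are bounded on the generic disc all lie in its part of minimal slope. Since $\M$ is generically ordinary, this part is a line. It is not killed by $L_0$, as one sees from weak admissibility at an ordinary point.

Let $0\ne w\in\ker L_0\otimes\mathcal E$. If the $L_j(w)$ were bounded, then the function $f$ attached to the horizontal section through $w$ would be bounded on the generic disc. So would its derivatives, and hence the section itself. This is impossible. Thus the lattices
$$\{w\in\ker L_0\otimes\mathcal E\ :\ |L_j(w)|\le1\text{ for all }j\le I\}\qquad(I\ge m)$$
decrease and have intersection zero. The field $\mathcal E$ is complete and discretely valued, so they tend to zero.

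Therefore, for any $B$, there are $m$ of the forms $L_j$, with $j\le I=I(B)$, whose matrix on $\ker L_0$ has an inverse of Gauss norm at most $1/(2B)$. This is a condition on finitely many rational functions. So for small $s(x)$,
$$\max_{j\le I}|L_j(\bv(x))|\ge B\,|\bv(x)| .$$
On the other hand $|L_j(\bv(x))|\le C_k|\bv(x)|$ for $j<k$. Take $B=4C_k$, and take $\ve$ with $p^{-\ve I}\ge1/2$. On the disc $v(t-x)\ge\ve$, the largest term of the Taylor series of $f$ then has index at least $k$. This proves the claim.

\emph{Step 3.} Put $s=s(x)$ and $e=[K_0(x):K_0]$. Then $e\ge1/s$. Take $k\ge4C$, the corresponding $\ve$, and $s<\ve$. Suppose the disc $v(t-x)\ge\ve$ contains $\kappa$ conjugates of $x$. Its conjugates are $e/\kappa$ disjoint discs in the circle $v(u)=s$, and each contains at least $k$ zeros of $f$. So $ke/\kappa\le C/s\le Ce$, which gives $\kappa\ge4$.
\end{proof}

\subsection{Conjugates}
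Let $x$ be exceptional and lie in a good disc. Let $\tau\in G_{\Q_p}$ act on $K_0$ as $\sigma^m$ with $m\ge0$; we say that $\tau$ has degree $m$. We have $F(\tau x)\in Z_{\tau\xi(x)}$ and $\Phi^m\sigma^m\xi(x)=\xi(x)$. Therefore
\begin{equation}\label{conj}
\Phi^mF(\tau x)\in Z_{\xi(x)} .
\end{equation}
If moreover $\tau x=\zeta x$ with $\zeta\in\mu_N$, then by Lemma \ref{xi}
\begin{equation}\label{gamma}
\xi(x)\text{ is fixed by }\gamma=p^{-m(n-1)/2}\,\Phi^m\circ\zeta\in\Sp(D).
\end{equation}

\begin{prop}\label{reduce}
Suppose there are infinitely many exceptional points. Then infinitely many of them, pairwise non-conjugate over $\Q$ and of one type, lie in a closed subdisc $v(u)\ge\ve>0$ of one residue disc. If this disc is good, we may assume that $r=[\Q_p(x^N):\Q_p]$ is constant, and that either $r\le2$, or $r=3$, $n=4$ and the type is reductive.
\end{prop}

\begin{proof}
Start with infinitely many pairwise non-conjugate points of one type. We form tuples of conjugates of these points, so the coordinates always have finite fibres.

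Suppose that $s(x)\to0$ along a subsequence. Lemma \ref{cluster} gives quadruples of conjugates with $v(x_i-x_1)\ge\ve$. Their $N$th powers are distinct, because $p\nmid N$ and $|x_1|$ is close to $1$. By overconvergence, parallel transport converges on this tube over some affinoid strict neighbourhood of the good discs. That neighbourhood contains our points once $s(x)$ is small. All four flags lie in $Z_{\xi(x)}$, since $\xi(x)$ is defined over $K_0$. This contradicts Corollary \ref{tube} for $S_4$.

So $s(x)\ge\ve$ for some $0<\ve\le1$. Suppose the points meet infinitely many residue discs. We may then assume that the discs are good and that the reduction of $x^N$ has degree at least $4$ over $\F_p$. Take $\tau$ of degree one and put $x_i=\tau^{i-1}x$ for $1\le i\le4$. These quadruples lie in the affinoid $v(x_{i+1}-x_i^p)\ge\ve$ over the good discs. Parallel transport from $x_{i+1}$ to $x_i^p$, followed by $A(x_i)$, gives horizontal similitudes there. By (\ref{conj}) we contradict Corollary \ref{tube} again.

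So we may assume that all the points lie in one closed disc. Suppose it is good. If $r\ge k$, there are $\tau_1=1,\tau_2,\dots,\tau_k$ of degrees less than $k$ with the $\tau_ix^N$ distinct. We may assume that these degrees do not depend on $x$. Now apply (\ref{conj}), Lemma \ref{count}(1) and Corollary \ref{tube}, with $k=3$ and $k=4$.
\end{proof}

\section{Points of small degree}\label{small}

\subsection{A group theoretic argument}

\begin{lem}\label{generic}
Let $\gamma\in\Sp(D)$ satisfy $\dim\ker(\gamma\mp1)\le g$ and $\gamma^2\ne1$. Then a general flag $F$ is opposite to $\gamma F$.
\end{lem}

\begin{proof}
We must find, for each $a\le g$, an isotropic subspace of dimension $a$ on which the form $b(y,y')=\langle y,\gamma y'\rangle$ is non-degenerate. This is an open condition on $\gamma$, so we may replace $\gamma$ by an element in the closure of its conjugacy class.

Let $2m_\pm$ and $k_\pm$ be the dimensions of the generalized eigenspace and of the eigenspace for $\pm1$. By the dominance order on unipotent classes, we may assume that $D$ is an orthogonal sum of $\gamma$-stable planes, on exactly $s_\pm=\max(0,k_\pm-m_\pm)$ of which $\gamma$ is the scalar $\pm1$. Since $\gamma^2\ne1$, some plane is non-scalar.

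Say $s_+\ge s_-$. As $s_+\le g-m_+$, we can match each plane with $\gamma=1$ to a different plane $P$ on which $\gamma-1$ is invertible, in such a way that all the planes with $\gamma=-1$ are used. In a matched pair, the graph of an anti-isometry is Lagrangian. On this graph $b$ is the form $\langle y,(\gamma-1)y'\rangle$ of $P$, so it is non-degenerate. On a non-scalar plane, $b$ is non-zero on a general line; the same holds for the graph of this line if the plane is matched. Sums of these subspaces have every dimension up to $g$.
\end{proof}

\begin{lem}\label{irred}
Let $D=D'\perp D''$ be $\gamma$-stable. Suppose that $\gamma$ has four distinct eigenvalues on the four-dimensional space $D'$, and that $D''$ is zero or satisfies the hypotheses of Lemma \ref{generic}. Then a general flag lies in no $Z_\xi$ with $\gamma\xi=\xi$, for any type.
\end{lem}

\begin{proof}
Such a flag $F$ has $\gamma F\in Z_\xi$ as well. A general $F$ is opposite to $\gamma F$, so isotropic types are excluded by Lemma \ref{opp}.

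Let $\xi=\fh$. The opposite flags $F,\gamma F$ split $D$ into lines $\Lambda_1,\dots,\Lambda_n$, where $\Lambda_1=\langle y\rangle$ is the top line of $F$ and $\Lambda_n=\gamma\Lambda_1$. Let $\mu$ be the grading element of this splitting. Two Borel subalgebras of $\fh$ share a Cartan subalgebra, so $\fh$ contains $\mu$. It also contains $\mu'=\gamma\mu\gamma^{-1}$. We claim that, for general $F$:
\begin{enumerate}
\item[(a)] $\langle\mu'y,y\rangle\ne0$;
\item[(b)] $\gamma^2y$ has a non-zero component in $\Lambda_j\oplus\Lambda_{n+1-j}$ for each $1<j\le g$.
\end{enumerate}
These conditions are open, so it is enough to realize each of them once.

For (a), choose a $\gamma$-stable symplectic plane $P\subset D'$ on which $\gamma^2$ is not scalar. Take $F$ adapted to $P\perp P^\perp$, with $y\in P$ general. The eigenlines of $\mu'$ in $P$ are spanned by $\gamma y$ and $\gamma^2y$, so $y$ is not an eigenvector.

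For (b), take $F$ adapted to $D'\perp D''$, with $D'$ in the positions $1,j,n+1-j,n$ and general there. Then $y,\gamma y,\gamma^2y$ are independent.

By (a), the component of $\mu'$ of extreme degree for ${\rm ad}\,\mu$ is a nilpotent element of rank one sending $\Lambda_1$ to $\Lambda_n$. It lies in $\fh$. So the irreducible $\fh$-summand $U$ containing $y$ also contains $\gamma y$. Hence $U$ is non-degenerate and $\gamma$-stable. It is a sum of planes $\Lambda_j\oplus\Lambda_{n+1-j}$, so (b) gives $U=D$. Then $\fh$ is irreducible and contains a nilpotent element of rank one, so $\fh=\fg$, a contradiction.
\end{proof}

\subsection{The Fermat disc}

\begin{prop}\label{fermat}
In Case D, the disc of Proposition \ref{reduce} does not have centre $0$.
\end{prop}

\begin{proof}
Suppose it does. The elements $\gamma$ of (\ref{gamma}) permute the lines $D_j$ through multiplication by $2^{\pm m}$ on $\Z/N\Z$. On the span of a cycle of this permutation, $\gamma$ has distinct eigenvalues. If the cycle contains $-j$ along with $j$, its span is symplectic, so none of these eigenvalues is $\pm1$.

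Choose a prime power $N'\ne1,3$ dividing $N$, and let $D^\circ$ be the span of the $D_j$ with $j$ of order $N'$. The group $(\Z/N'\Z)^\times$ is cyclic, so the cycles of even length in $D^\circ$ are stable under $j\mapsto-j$.

\emph{The case $r=1$.} There is a $\tau$ of degree one with $\tau x\in\mu_Nx$. We may assume that the resulting $\gamma$ does not depend on $x$. All cycles have length at least $2$, and each carries an eigenvalue other than $\pm1$.

The cycles in $D^\circ$ have length at least $3$. If their length is even, each spans a symplectic space of dimension at least $4$ with distinct eigenvalues. Suppose their length is odd. The span of a cycle $O$ is a direct summand of the admissible filtered module at $t=0$. So its slope is the average of the $N/2-j$ for $j\in O$, which is non-zero. The eigenvalues on $O\cup-O$ are therefore distinct.

In both cases we find $D'\subset D^\circ$ as in Lemma \ref{irred}, and $\gamma$ has no eigenvalue $\pm1$ on $D^\circ$. Each other cycle contributes at most one to each of $\ker(\gamma\mp1)$. So $D''=D'^\perp$ is also as in that lemma. Hence $F(x)$ lies in a fixed proper closed subset of $\Fl$. The map $F$ is Zariski dense, so this holds for only finitely many $x$ in a closed disc, a contradiction.

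\emph{The case $r=2$, or $r=3$ and $N=5$.} There is a $\tau$ with $\tau x\in\mu_Nx$ of degree $2$ or $6$ respectively. So we obtain a $\gamma$, which we may assume fixed, that acts through multiplication by $4^{\pm1}$.

All cycles have length at least $2$, except those of the two elements of order $3$ when $3\mid N$. In $D^\circ$ the cycles have even length, or odd length at least $3$. So $D^\circ$ contributes at most $\frac12\dim D^\circ-1$ to each of $\ker(\gamma\mp1)$. Hence $\gamma$ satisfies the hypotheses of Lemma \ref{generic}. After discarding finitely many $x$, the flag $F(x)$ is opposite to $\gamma F(x)$.

Let $S\subset\Fl^2$ be the closure of the set of $(F_1,F_2)$ such that $F_1$ is opposite to $\gamma F_1$ and $(F_1,\gamma F_1,F_2)\in S_3$. The opposite pairs form one open $G$-orbit, and $S_3$ is $G$-stable of codimension at least $2$. So $S$ has codimension at least $2$.

Choose $\tau'$ of degree $m'\le1$ with $\tau'x^N\ne x^N$. By (\ref{conj}) and (\ref{gamma}), the pair $(F(x),\Phi^{m'}F(\tau'x))$ lies in $S$. This contradicts Corollary \ref{tube}.
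\end{proof}

\subsection{General pencils}

\begin{prop}\label{general}
In Case G there are only finitely many exceptional points.
\end{prop}

\begin{proof}
Suppose not, and apply Proposition \ref{reduce}. The type is isotropic and $r\le2$. Let $\gamma$ be as in (\ref{gamma}), with $m$ the residue degree of $\Q_p(x)$, which we may assume fixed. After extending coefficients, every $\gamma$-stable subspace gives a subobject of $D_{\rm cris}(V_{x,p})$.

\emph{The case $r=1$.} An eigenspace for $\pm1$ of dimension greater than $g$ would contain a line of slope $0$ and positive Hodge weight. If $\gamma^2=1$, then $\langle y,\gamma y\rangle=0$ for all $y$. Taking $y$ in the top Hodge line, the span of $y$ and $\gamma y$ would have slope $0$ and positive Hodge degree. Both conclusions contradict weak admissibility.

So Lemma \ref{generic} applies, and $F(x)$ is opposite to $\gamma F(x)$ for all but finitely many $x$. This contradicts Lemma \ref{opp}.

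\emph{The case $r=2$.} By (\ref{conj}) we have two flags $F_1,F_2\in Z_{\xi(x)}$, coming from the two conjugates of $x$. If $\gamma$ were scalar, weak admissibility would force them to be opposite. So $\gamma$ is not scalar.

Put $a=|J|$. We claim that the fixed locus $\cP^\gamma$ has codimension at least $\max(1,a-1)$. It is a proper subset. To bound its dimension we may, by semicontinuity, degenerate $\gamma$ in $\mathbb P({\rm End}\,D/\text{scalars})$ to a highest weight vector. This vector is
$$y\mapsto\langle y,e_1\rangle e_1\qquad\text{or}\qquad y\mapsto\langle y,e_1\rangle e_2-\langle y,e_2\rangle e_1,$$
where $e_1,e_2$ span an isotropic plane. A subspace stable under it is orthogonal to $e_1$ or meets this plane. These conditions have codimension at least $a-1$, which proves the claim.

We have $\deg J\ge\frac12$ if $a$ is odd, and $\deg J\ge1$ if $a=2$. So the dimension bound in Lemma \ref{opp} is smaller than $\max(1,a-1)$. Hence a general translate of the set described there misses $\cP^\gamma$.

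Thus the pairs of flags lying in some $Z_W$ with $W\in\cP^\gamma$ avoid the open $G$-orbit of $\Fl^2$, and are not dense in any orbit of codimension one. Their closure has codimension at least $2$. This contradicts Corollary \ref{tube}.
\end{proof}

\section{Proofs of the main theorems}\label{proofs}

Theorem \ref{main2} is Proposition \ref{general}. It remains to prove Theorem \ref{main1}.

\subsection{Open image}
Suppose there are infinitely many exceptional points in Case D. By Propositions \ref{reduce} and \ref{fermat}, infinitely many of one type lie in a closed disc with centre $a\ne0$.

By Proposition \ref{ord}, the slope decomposition of $D_a$ is given by a grading element $\nu$. Each $\xi(x)$ is $\varphi$-stable, hence $\nu$-stable. Let $Z$ be the closure of the union of the $Z_\xi$ with $\xi$ stable under $\nu$ and $\cN$. It is a proper subset of $\Fl$ by Lemma \ref{count}(2), and it is stable under $\exp(c\cN)$ for all $c$.

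The period map is Zariski dense, and locally it differs from $F$ by a factor $\exp(\cN\log u)$. So $F$ does not map the whole disc into $Z$. Hence $F(x)\in Z$ for only finitely many $x$ in the closed disc, a contradiction.

Let $\Sigma_N$ be the finite set of exceptional points, and let $t\notin\Sigma_N$. The image of $\rho_{t,2}$ is Zariski dense in $\GSp_n$. So its Lie algebra is an ideal containing $\fg$. The similitude character is a non-zero power of the cyclotomic character, so the image is open. This proves (2).

\subsection{The Tate conjecture}
By (2), a class as in (3) is invariant under $\Sp_n$. The invariant tensors of $\Sp_n$ are generated by the symplectic form. This form is the class of the projector onto $V_{t,2}$, which is algebraic. This proves (3).

\subsection{Semisimplicity}
The $\rho_{t,\ell}^{\rm ss}$ form a compatible system. By Hui's theorem \cite[Theorem 3.19]{Hui}, the semisimple rank of their algebraic monodromy groups does not depend on $\ell$. By (2) it equals $g$.

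So the Zariski closure of the image of $\rho_{t,\ell}$ contains a semisimple subgroup of rank $g$ of $\Sp_n$. Over $\bQ_\ell$ such a subgroup is the product of the symplectic groups of an orthogonal decomposition, and it stabilizes no non-zero isotropic subspace. As in the proof of Lemma \ref{xi}, the unipotent radical is therefore trivial. This proves (1). \qed

\begin{thebibliography}{99}
\bibitem{BBU} G. Baldi, G. Binyamini and D. Urbanik, Algebraic Hodge generic points are dense, arXiv:2606.08882.
\bibitem{BKU} G. Baldi, B. Klingler and E. Ullmo, On the distribution of the Hodge locus, Invent. Math. 235 (2024).
\bibitem{BGHT} T. Barnet-Lamb, D. Geraghty, M. Harris and R. Taylor, A family of Calabi--Yau varieties and potential automorphy II, Publ. RIMS 47 (2011).
\bibitem{Bei} A. Beilinson, On the crystalline period map, Camb. J. Math. 1 (2013).
\bibitem{Be} P. Berthelot, G\'eom\'etrie rigide et cohomologie des vari\'et\'es alg\'ebriques de caract\'eristique $p$, M\'em. Soc. Math. France 23 (1986).
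\bibitem{BO78} P. Berthelot and A. Ogus, Notes on crystalline cohomology, Princeton, 1978.
\bibitem{BO83} P. Berthelot and A. Ogus, $F$-isocrystals and de Rham cohomology I, Invent. Math. 72 (1983).
\bibitem{BH} F. Beukers and G. Heckman, Monodromy for the hypergeometric function ${}_nF_{n-1}$, Invent. Math. 95 (1989).
\bibitem{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo, A differential approach to Ax--Schanuel, I, arXiv:2102.03384.
\bibitem{Bu} A. Buium, Geometry of $p$-jets, Duke Math. J. 82 (1996).
\bibitem{CT} A. Cadoret and A. Tamagawa, A uniform open image theorem for $\ell$-adic representations II, Duke Math. J. 162 (2013).
\bibitem{CS} Y. Chen and E. Scheidegger, Rank-two attractors and modularity for a mirror bicubic, arXiv:2611.30234.
\bibitem{ChT} B. Chiarellotto and N. Tsuzuki, Log-growth filtration and Frobenius slope filtration of $F$-isocrystals at the generic and special points, Doc. Math. 16 (2011).
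\bibitem{Co} R. Coleman, Ramified torsion points on curves, Duke Math. J. 54 (1987).
\bibitem{De73} P. Deligne, Cohomologie des intersections compl\`etes, SGA 7 II, Expos\'e XI.
\bibitem{De87} P. Deligne, Un th\'eor\`eme de finitude pour la monodromie, Progr. Math. 67 (1987).
\bibitem{HSBT} M. Harris, N. Shepherd-Barron and R. Taylor, A family of Calabi--Yau varieties and potential automorphy, Ann. of Math. 171 (2010).
\bibitem{Hui} C. Y. Hui, Monodromy of Galois representations and equal-rank subalgebra equivalence, Math. Res. Lett. 20 (2013).
\bibitem{HK} O. Hyodo and K. Kato, Semi-stable reduction and crystalline cohomology with logarithmic poles, Ast\'erisque 223 (1994).
\bibitem{Ka72} N. Katz, Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration), Invent. Math. 18 (1972).
\bibitem{Ka90} N. Katz, Exponential sums and differential equations, Ann. of Math. Stud. 124, 1990.
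\bibitem{Ke} K. Kedlaya, Semistable reduction for overconvergent $F$-isocrystals I, Compos. Math. 143 (2007).
\bibitem{Kr} T. Kreutz, $\ell$-Galois special subvarieties and the Mumford--Tate conjecture, arXiv:2111.01126.
\bibitem{LV} B. Lawrence and A. Venkatesh, Diophantine problems and $p$-adic period mappings, Invent. Math. 221 (2020).
\bibitem{OAI} OpenAI, Elliptic squares and Zilber--Pink for curves in $\mathcal A_2$, preprint, 2026.
\bibitem{Qi} L. Qian, Ordinarity of local Galois representation arising from Dwork motives, arXiv:2103.00106.
\bibitem{Se} A. Seidenberg, Abstract differential algebra and the analytic case, Proc. Amer. Math. Soc. 9 (1958).
\bibitem{Ts} T. Tsuji, $p$-adic \'etale cohomology and crystalline cohomology in the semi-stable reduction case, Invent. Math. 137 (1999).
\bibitem{Tsu} N. Tsuzuki, Minimal slope conjecture of $F$-isocrystals, Invent. Math. 231 (2023); arXiv:1910.03871.
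\bibitem{TY} N. Tsuzuki and T. Yamauchi, Automorphy of mod 2 Galois representations associated to the quintic Dwork family and reciprocity of some quintic trinomials, preprint.
\bibitem{Y} T. Yamauchi, The residual monodromy for the Dwork family in even characteristic and its applications to Galois representations, arXiv preprint, 2025.
\end{thebibliography}

\end{document}
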